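\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\psh}{PSH}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Pluripolar hulls of analytic sets of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pluripolar hull of an irreducible analytic set of any dimension $m$ is its maximal plurifinely holomorphic extension, up to a set whose projection to $\CC^m$ is pluripolar. In particular, the hull has countably many sheets. For $m\ge2$ the exceptional set cannot be omitted, and it need not contain even a finely holomorphic curve.
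\end{abstract}
\maketitle

\section{Introduction}\label{S:in}

The maximal analytic extension of a germ is built from chains of function elements, and by the theorem of Poincar\'e and Volterra it has at most countably many sheets. Pluripotential theory offers a second notion of extension, in which no chains appear. The {\it pluripolar hull} of a set $A$ in a domain $D\subset\CC^n$ is
$$A^*_D=\bigcap\bigl\{u^{-1}(-\infty):\ u\in\psh(D),\ u|_A=-\infty\bigr\}.$$
If $A$ is a piece of an analytic set, then $A^*_D$ contains its analytic extensions within $D$. The definition gives no hint of what else it may contain.

Levenberg, Martin and Poletsky \cite{LMP} expected that the graph of a non-extendible holomorphic function is its own hull. Edigarian and Wiegerinck \cite{EW1} disproved this, and the examples in \cite{Z,EJ,PW} show that the hull can have several sheets over the domain of existence of the function. Poletsky and Wiegerinck \cite{PW} then put the general question of describing the hulls of analytic sets that have no analytic extension.

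A candidate for the answer came from Edlund and J\"oricke \cite{EJ}, who explained the known examples by {\it fine} analytic continuation. For functions of one variable they also proved that the projection of the hull is finely open, and they asked whether its generic fiber can be uncountable. It is now known that, in any number of variables, the hull of a graph contains all its plurifinely holomorphic extensions \cite{EEW,MW2,EFW}. Wiegerinck conjectured that the hull of a graph consists of these extensions; see \cite{W1,W2}. This was confirmed for functions of one variable with a closed polar singular set \cite{EW2,EEW} and tested on the examples in \cite{W2}. In several variables the statement needs a correction. As remarked in \cite{EEW}, the hull of the graph of $(z_1-z_2^2)f(z)$ contains a parabola, whatever $f$ is.

In this paper we prove the conjecture in all dimensions and codimensions, up to an exceptional set of this lower-dimensional kind. Let $D$ be pseudoconvex, let $A$ be an irreducible analytic set of dimension $m$ in an open subset of $D$, and let $\pi:\CC^n\to\CC^m$ be a projection that has rank $m$ somewhere on $A$. Denote by $\widehat A$ the maximal plurifinely holomorphic extension of $A$ in $D$. Theorem \ref{t:main} states that
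$$\widehat A\subset A^*_D\subset\widehat A\cup\pi^{-1}(P),\qquad P\subset\CC^m\text{ pluripolar},$$
and that countably many plurifinely holomorphic graphs suffice in the second inclusion. Two consequences do not mention the fine topology. The fibers of $A^*_D$ outside a pluripolar set are countable. And if $A^*_D$ contains another irreducible analytic set $A'$ of dimension $m$, then the hull of $A'$ contains $A$.

For $m\ge2$ nothing comparable can be said over $P$. In Section \ref{S:ex} we show that the hull of any compact pluripolar set in $\CC^m$, provided it is closed, reappears in the hull of the graph of a holomorphic function on a ball. So the exceptional part can be a Wermer-type set without finely holomorphic curves.

The main task is to produce sheets in a set that is defined only by inequalities. This is done in Section \ref{S:sh}, for hypersurfaces, from a single property: the $\eps$-neighborhood of a compact piece of $A$ has capacity $O(1/\log(1/\eps))$. The relative extremal functions of these neighborhoods give positive forms that concentrate on the hull. We integrate them over the fibers of $\pi$ and obtain functions whose Dirichlet integrals with respect to all Monge--Amp\`ere currents are bounded. Such functions cannot separate sets that are close in the plurifine topology. It follows that a point of a fiber neither disappears nor splits over a plurifine neighborhood, and that it moves holomorphically. In Section \ref{S:hu} a maximum principle shows that the resulting sheets are connected with $A$.

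The integration by parts in Lemma \ref{l:en} is that of B\l ocki \cite{B}. The seminorm in Lemma \ref{l:bal} is modelled on the complex Sobolev space of Dinh and Sibony \cite{DS} and Vigny \cite{V}, although we use no results about that space.

\section{Plurifine extensions}\label{S:pe}

We use the basic results of Bedford and Taylor \cite{BT1}, \cite{K}: the monotone convergence theorem, the comparison principle, quasicontinuity, the pluripolarity of negligible sets, and the fact that a non-pluripolar Borel set contains a non-pluripolar compact set. The Monge--Amp\`ere capacity is denoted by $\capa$. ``Quasi-every'' (q.e.) means outside a pluripolar set. We take $dd^c=2i\partial\dbar$ and write
$$[u]=du\wedge d^cu.$$

The {\it plurifine topology} $\cF$ on $\CC^m$ is the weakest one in which all plurisubharmonic functions are continuous. The sets $\{z\in B_0:\phi(z)>0\}$, where $B_0$ is a ball and $\phi$ is bounded and plurisubharmonic near $\overline B_0$, form a base. Every union of $\cF$-open sets differs from a countable subunion by a pluripolar set \cite{BT2}; this is the quasi-Lindel\"of property. The topology is locally connected \cite{MW1}. Non-empty $\cF$-open sets have positive measure, and an $\cF$-open set has at most countably many $\cF$-components.

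A function of one variable on a finely open set is {\it finely holomorphic} if every point has a compact fine neighborhood on which the function is a uniform limit of rational functions. A map on an $\cF$-open set in $\CC^m$ is {\it $\cF$-holomorphic} if it is $\cF$-continuous and its components are finely holomorphic on every complex line. Such maps are called weakly $\cF$-holomorphic in \cite{EFW}. We need two facts about them.

\begin{itemize}
\item[(F1)] If $f$ is $\cF$-holomorphic on an $\cF$-domain $V$ and $u$ is plurisubharmonic near $f(V)$, then the set $\{u\circ f=-\infty\}$ is either pluripolar or equal to $V$ \cite[Thm. 2.4(d), Prop. 2.9(b)]{EFW}.
\item[(F2)] A function on a finely open set $V\subset\CC$ is finely holomorphic if it is the Cauchy transform of a compactly supported $L^2$ function that vanishes a.e. on $V$ (\cite{F}; see also \cite[Section 2]{EEW}).
\end{itemize}

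Let $0<m<n$. We write the points of $\CC^n=\CC^m\times\CC^{n-m}$ as $x=(z,w)$ and put $\pi(x)=z$. Let $A$ be an irreducible analytic set of dimension $m$ in an open subset of a domain $D\subset\CC^n$. We choose linear coordinates so that $\pi$ has rank $m$ at some regular point of $A$. Then $A$ contains the graph $\Sigma_0$ of a holomorphic map on a polydisk.

\begin{definition}
A {\it sheet} is a subset of $D$ that is the graph of an $\cF$-holomorphic map from an $\cF$-domain in $\CC^m$ to $\CC^{n-m}$. Two sheets are {\it adjacent} if they coincide over a non-empty $\cF$-open set. They are {\it linked} if they are the ends of a finite chain of sheets in which each is adjacent to the next. The {\it maximal plurifine extension} $\widehat A$ is the union of all sheets linked to $\Sigma_0$.
\end{definition}

The regular points of $A$ where $\pi$ has rank $m$ form a connected set, so $\widehat A$ does not depend on $\Sigma_0$. The following proposition contains the known half of the main theorem.

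\begin{prop}\label{p:easy}
We have $\widehat A\subset A^*_D$. If sheets $\Sigma$ and $\Sigma'$ are not adjacent, then $\pi(\Sigma\cap\Sigma')$ is pluripolar.
\end{prop}
\begin{proof}
By (F1), a function in $\psh(D)$ that is $-\infty$ on a sheet is $-\infty$ on every adjacent sheet. For the second statement, let $f$ and $f'$ be the defining maps and apply (F1) to $\log|f-f'|$ on each of the countably many $\cF$-components of their common domain.
\end{proof}

Let $K$ be a compact set in a bounded hyperconvex domain $\Omega\subset\CC^n$. Its {\it harmonic measure} is
$$\omega(x)=\omega(x,K,\Omega)=-\sup\{h(x):\ h\in\psh(\Omega),\ h\le0,\ h|_K\le-1\}.$$
We put $\omega=0$ outside $\Omega$. For large $j$ let
$$K_j=\{x:\dist(x,K)\le e^{-j}\},\qquad u_j=-\omega(\cdot,K_j,\Omega).$$
The functions $u_j$ are continuous and plurisubharmonic in $\Omega$, tend to $0$ at $\partial\Omega$, and increase to $-\omega$. The total mass of $(dd^cu_j)^n$ is $\capa(K_j,\Omega)$; see \cite[Sections 4.5, 4.6]{K}. Hence $\omega$ is upper semicontinuous, and the sets
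$$H_c=\{\omega\ge c\},\qquad c>0,$$
are compact in $\Omega$.

If $K$ is pluripolar, then $\{\omega>0\}$ is the hull of $K$ with respect to the negative plurisubharmonic functions on $\Omega$. So if $D$ is pseudoconvex and is exhausted by hyperconvex domains $\Omega_i\Subset D$ containing $K$, then by \cite[Thm. 2.4]{LP}
\begin{equation}\label{e:LP}
K^*_D=\bigcup_i\{\omega(\cdot,K,\Omega_i)>0\}.
\end{equation}

The harmonic measure satisfies a maximum principle off $K$.

\begin{lemma}\label{l:max}
Let $q\in\Omega\setminus K$ and $\eps>0$, and let $\psi$ be plurisubharmonic near $q$ with $\psi(q)>-\infty$. Then $\omega+\psi+\eps|x|^2$ does not have a local maximum at $q$.
\end{lemma}
\begin{proof}
Suppose it does. After adding a pluriharmonic function to $\psi$, we have $\omega+\psi\le-\eps|x-q|^2$ on a closed ball $\overline B(q,r)\subset\Omega\setminus K$, with equality at $q$. Put $\psi'=\psi+\eps r^2/2$. The lower semicontinuous functions $u_j-\psi'$ increase to a limit that is positive on the sphere $|x-q|=r$. Hence $u_j>\psi'$ on this sphere for some $j$. The function equal to $\max\{u_j,\psi'\}$ in the ball and to $u_j$ outside it is plurisubharmonic, non-positive, and equal to $-1$ on $K$. Thus $\psi'(q)\le-\omega(q)=\psi(q)$, which is false.
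\end{proof}

The next three lemmas concern the base $\CC^m$. The first one lets us use compactness arguments with $\cF$-open sets.

\begin{lemma}\label{l:qo}
Let $B'\Subset B$ be balls in $\CC^m$, let $P$ be pluripolar, and let $V_1,V_2,\dots$ be $\cF$-open. There is a function $u\in\psh(B)$ with $u\le0$, $u\not\equiv-\infty$ and $u=-\infty$ on $P\cap B'$ such that, for every $M$, each $V_i$ meets $\{z\in B':u(z)\ge-M\}$ in a relatively open set.
\end{lemma}
\begin{proof}
After enlarging $P$ we may assume that each $V_i$ is a countable union of basic sets. By quasicontinuity there is a decreasing sequence of open sets $O_k$ with $P\cap B'\subset O_k\subset B'$ and $\capa(O_k,B)\to0$ such that the functions defining all these basic sets are continuous in $B'\setminus O_k$, wherever they are defined. The relative extremal functions of $O_k$ in $B$ tend to $0$ in $L^1$. Pass to a subsequence for which their sum $u$ converges in $L^1$. Then $u\le-k$ on $O_k$, so the set $\{u\ge-M\}$ misses $O_k$ for $k>M$.
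\end{proof}

Fix a ball $B\subset\CC^m$. Let $\mathcal U$ be the set of plurisubharmonic functions on $B$ with values in $[-1,0]$. Let $\mathcal T$ be the set of currents $dd^c\phi_1\wedge\dots\wedge dd^c\phi_{m-1}$ with $\phi_i\in\mathcal U$. For a real function $\Psi\in C^2_0(B)$ put
$$\|\Psi\|^2=\sup_{T\in\mathcal T}\int_B[\Psi]\wedge T.$$
Functions that are bounded in this seminorm cannot distinguish a set from its $\cF$-closure, in the following sense.

\begin{lemma}\label{l:bal}
Let $X\subset B$ be a Borel set and $Y\subset B$ an $F_\sigma$ set. Suppose that $X$ meets the $\cF$-closure of $Y$ in a non-pluripolar set. Then there are $v,v_k\in\mathcal U$ with the following properties. The measure $\nu=(dd^cv)^m$ is non-zero and is carried by a compact subset of $X$. Each measure $\nu_k=(dd^cv_k)^m$ is carried by a compact subset of $Y$. Moreover, $\nu_k\to\nu$ weakly, and for each compact set $L\subset B$ there are numbers $\eps_k\to0$ such that
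\begin{equation}\label{e:bal}
\Bigl|\int\Psi\,d\nu_k-\int\Psi\,d\nu\Bigr|\le\eps_k\|\Psi\|\qquad\text{whenever }\supp\Psi\subset L.
\end{equation}
\end{lemma}
\begin{proof}
By the quasi-Lindel\"of property, the $\cF$-closure of $Y$ differs from a Borel set by a pluripolar set. So it contains a non-pluripolar compact set $X_0\subset X$. Let $v$ be the regularized relative extremal function of $X_0$ in $B$. Then $\nu$ is non-zero and is carried by $X_0$.

Write $Y$ as an increasing union of compact sets $Y_k$, and let $v_k$ be the upper semicontinuous regularization of
$$\sup\{h\in\psh(B):\ h\le0,\ h\le v\text{ on }Y_k\}.$$
Then $v\le v_k\le0$ and $v_k=v$ q.e. on $Y_k$. The usual balayage argument shows that $\nu_k=0$ outside $Y_k$.

The $v_k$ decrease to a plurisubharmonic function $v_\infty\ge v$. Choose $p\in\psh(B)$, $p\le0$, $p\not\equiv-\infty$, such that outside $P=\{p=-\infty\}$ we have $v_\infty=v$ on $Y$ and $v=-1$ on $X_0$. Since $P$ is $\cF$-closed, $X_0\setminus P$ lies in the $\cF$-closure of $Y\setminus P$. By $\cF$-continuity, $v_\infty=-1$ on $X_0\setminus P$. Therefore $v_\infty+\eps p\le v$ for all $\eps>0$, and so $v_\infty=v$. In particular $\nu_k\to\nu$ weakly.

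Put $T_{ik}=(dd^cv_k)^i\wedge(dd^cv)^{m-1-i}\in\mathcal T$. Integration by parts and the Cauchy--Schwarz inequality give
\begin{align*}
\Bigl|\int\Psi\,d(\nu_k-\nu)\Bigr|&=\Bigl|\sum_{i=0}^{m-1}\int d\Psi\wedge d^c(v_k-v)\wedge T_{ik}\Bigr|\\
&\le\|\Psi\|\sum_{i=0}^{m-1}\Bigl(\int_L[v_k-v]\wedge T_{ik}\Bigr)^{1/2}.
\end{align*}
We have $[v_k-v]=2[v_k]+2[v]-[v_k+v]$, and $[h]=\frac12dd^c(h+2)^2-(h+2)dd^ch$ for plurisubharmonic $h$ with values in $[-2,0]$. So the monotone convergence theorem shows that the positive measures $[v_k-v]\wedge T_{ik}$ tend weakly to $0$. This proves \eqref{e:bal}.
\end{proof}

We will recognize $\cF$-holomorphic functions by the following criterion.

\begin{lemma}\label{l:hol}
Let $\phi$ be bounded and plurisubharmonic near a closed ball $\overline B_0$, and let $W_0=\{z\in\overline B_0:\phi(z)\ge0\}$. Let $f_j$ be $C^1$ functions on neighborhoods of $W_0$ such that $f_j\to f$ uniformly on $W_0$ and $\int_{W_0}|\dbar f_j|^2\to0$. Then $f$ is $\cF$-holomorphic on $V=\{z\in B_0:\phi(z)>0\}$.
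\end{lemma}
\begin{proof}
The function $f$ is continuous on the compact set $W_0$, and we extend it continuously to $\CC^m$. Fix a point of $V$ and a complex line through it. Choose affine coordinates $z=(\zeta,t)\in\CC\times\CC^{m-1}$ in which the point is $0$ and the line is $\{t=0\}$. Take a polydisk $\Delta\times\Delta'\Subset B_0$ about $0$ and a function $\theta\in C_0^\infty(\Delta\times\Delta')$ equal to $1$ near $0$. Take $\chi\in C^\infty(\RR)$ equal to $0$ on $(-\infty,0]$ and to $1$ near $\phi(0)$.

The function $\rho=\theta\,\chi(\phi)$ belongs to the Sobolev space $W^{1,2}$, is supported in $W_0$, and equals $1$ on an $\cF$-open neighborhood $V'$ of $0$. Passing to the limit in $\dbar(\rho f_j)=f_j\dbar\rho+\rho\,\dbar f_j$, we get $\dbar(\rho f)=f\dbar\rho$. Hence for almost every $t$, as distributions in $\zeta$,
\begin{equation}\label{e:slice}
\partial_{\bar\zeta}\bigl((\rho f)(\cdot,t)\bigr)=f(\cdot,t)\,\partial_{\bar\zeta}\rho(\cdot,t).
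\end{equation}

We claim that \eqref{e:slice} holds at $t=0$; for $m=1$ there is nothing to prove. The function $I(t)=\int_\Delta\phi(\cdot,t)$ is plurisubharmonic. So there are $t_k\to0$ satisfying \eqref{e:slice} with $I(t_k)\to I(0)$. By upper semicontinuity and dominated convergence, $\int_\Delta(\phi(\cdot,t_k)-\phi(\cdot,0))^+\to0$. Thus $\phi(\cdot,t_k)\to\phi(\cdot,0)$ in $L^1(\Delta)$. Uniformly bounded subharmonic functions have locally uniformly bounded Dirichlet integrals. Therefore $\rho(\cdot,t_k)\to\rho(\cdot,0)$ weakly in $W^{1,2}(\CC)$. Since $f$ is continuous, the claim follows.

So on the line $\{t=0\}$ the function $\rho f$ equals a.e. the Cauchy transform of $f\partial_{\bar\zeta}\rho$. This density is in $L^2$, has compact support, and vanishes a.e. on the finely open set $V''=V'\cap\{t=0\}$. The Cauchy integral converges absolutely at every $\zeta_0\in V''$. Indeed, $\CC\setminus V''$ is thin at $\zeta_0$, so $|\zeta-\zeta_0|^{-2}$ is locally integrable over it, by Wiener's criterion and the estimate of area by logarithmic capacity. By (F2) the transform is finely holomorphic on $V''$. Both it and $f$ are finely continuous, so they agree everywhere on $V''$.
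\end{proof}

\section{Sheets in the level sets of the harmonic measure}\label{S:sh}

In this section $n=m+1$, $\Omega$ is a ball in $\CC^{m+1}$, and $B\subset\CC^m$ is a ball containing $\pi(\overline\Omega)$. About the compact set $K\subset\Omega$ we assume only that
\begin{equation}\label{e:cap}
\capa(K_j,\Omega)\le C/j
\end{equation}
for infinitely many $j$. The index $j$ will run through the large integers with this property. The letter $C$ denotes constants that do not depend on $j$.

By \eqref{e:cap}, $K$ is pluripolar. Take $U\in\psh(\CC^{m+1})$, $U\not\equiv-\infty$, equal to $-\infty$ on $K$ and hence on $\{\omega>0\}$. Choose $w_*$ with $U(\cdot,w_*)\not\equiv-\infty$ and put $N=\{z:U(z,w_*)=-\infty\}$. Then $N$ is a pluripolar Borel set, and for $z\notin N$ the fiber $\{w:\omega(z,w)>0\}$ is polar.

Let $h_j$ be the convolution of $u_j$ with a standard smoothing kernel. We take the support of the kernel so small that on $\Omega^j=\{x\in\Omega:\dist(x,\partial\Omega)>1/j\}$
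\begin{equation}\label{e:h}
-1\le h_j\le0,\qquad u_j\le h_j\le u_j+\frac1j,\qquad\int_{\Omega^j}(dd^ch_j)^{m+1}\le\frac Cj.
\end{equation}

\begin{lemma}\label{l:h}
{\rm(a)} If $x_j\to x\in\Omega$, then $\liminf h_j(x_j)\ge-\omega(x)$.

{\rm(b)} We have $h_j(x+y)\le-\omega(x)+o(1)$, uniformly for $x$ in a compact subset of $\Omega$ and $|y|\le e^{-j}$.
\end{lemma}
\begin{proof}
For (a), note that $h_j\ge u_i$ when $j\ge i$, and that the continuous functions $u_i$ increase to $-\omega$.

For (b), let $\delta_j$ be the supremum of $-u_j$ over the points of $\Omega$ within distance $2e^{-j}$ of $\partial\Omega$. Then $\delta_j\to0$, because the $u_j$ increase and tend to $0$ at $\partial\Omega$. Consider the function equal to $\max\{u_j(x),u_j(x+y)-\delta_j\}$ where $\dist(x,\partial\Omega)>e^{-j}$ and to $u_j(x)$ elsewhere in $\Omega$. It is plurisubharmonic and non-positive. It equals $-1$ on $K$, since $K+y\subset K_j$. Hence it is at most $-\omega$.
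\end{proof}

Fix a number $0<a<1$ and a smooth function $\eta:\CC\to[0,1]$. Put
$$g_j=\max\{-a-h_j,0\},\qquad\kappa_j=\eta(w)\,g_j^{m+3},\qquad\Theta_j=j\,dd^ch_j.$$
The $g_j$ are supported in a fixed compact subset of $\Omega$, and we extend them by $0$. The functions $\kappa_j$ are of class $C^2$. Let $\pi_*$ denote integration over the fibers of $\pi$, and put
$$F_j=\pi_*(\kappa_j^2\Theta_j),\qquad E_j=\pi_*([\kappa_j]\wedge\Theta_j).$$
Then $F_j$ is a non-negative $C^2$ function and $E_j$ is a positive $(1,1)$-form. Both are supported in a fixed compact subset of $B$. The value $F_j(z)$ is the total mass of the positive measure $\mu_{j,z}$ obtained by restricting $\kappa_j^2\Theta_j$ to the fiber over $z$. We often omit the index $j$.

The next lemma is where \eqref{e:cap} is used.

\begin{lemma}\label{l:en}
There is a constant $C$ such that for all $j$, $\phi\in\mathcal U$ and $T\in\mathcal T$
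$$\int_BF_j\,(dd^c\phi)^m\le C,\qquad\int_BE_j\wedge T\le C.$$
\end{lemma}
\begin{proof}
By regularization we may assume that all potentials are smooth. Let $\phi$ be a smooth plurisubharmonic function on $\Omega$ with values in $[-1,0]$, and let $R$ be a smooth closed positive $(m,m)$-form on $\Omega^j$. For $p\ge3$ we have $dd^cg^p\ge-pg^{p-1}dd^ch$, so
$$\int g^p\,dd^c\phi\wedge R=\int\phi\,dd^cg^p\wedge R\le p\int g^{p-1}dd^ch\wedge R.$$
Let $0\le k\le m$ and $p\ge m+2$. Applying this inequality $k$ times and using \eqref{e:h}, we obtain
\begin{equation}\label{e:bl}
\int g^p\,(dd^ch)^{m+1-k}\wedge dd^c\phi_1\wedge\dots\wedge dd^c\phi_k\le Cp^k/j
\end{equation}
for any such functions $\phi_1,\dots,\phi_k$. The case $k=m$ gives the first estimate.

For the second one we use
$$[\kappa]\le Cg^{2m+4}[h]+Cg^{2m+6}dd^c|w|^2.$$
The contribution of the last term is bounded by \eqref{e:bl} with $k=m$. By Stokes' theorem,
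$$(2m+5)\int g^{2m+4}[h]\wedge dd^ch\wedge T=\int g^{2m+5}(dd^ch)^2\wedge T,$$
and this is bounded by \eqref{e:bl} with $k=m-1$.
\end{proof}

In the opposite direction, each point of $H_c$ attracts a definite amount of mass. We write $\Delta(w_0,\tau)$ for the open disk with center $w_0$ and radius $\tau$.

\begin{lemma}\label{l:mass}
Let $c>a$. There is a constant $b>0$ with the following properties.

{\rm(a)} Let $0<\tau<\min\{1,\dist(H_c,\partial\Omega)\}$, and let $j$ be large, depending on $\tau$. If $(z,w_0)\in H_c$, $\eta=1$ on $\Delta(w_0,\tau)$, and $h_j(z,\cdot)>-a$ on $\partial\Delta(w_0,\tau)$, then $\mu_{j,z}(\Delta(w_0,\tau))\ge b$.

{\rm(b)} If $(z,w_0)\in H_c$, $z\notin N$, and $\eta=1$ near $w_0$, then every neighborhood of $w_0$ has $\mu_{j,z}$-measure at least $b$ for all large $j$.
\end{lemma}
\begin{proof}
Put $\sigma=(c-a)/3$ and
$$\ell(w)=-a-\sigma+\frac\sigma j\log\max\{|w-w_0|,e^{-j}\}.$$
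Then $\ell\le-a-\sigma$ on $\overline\Delta(w_0,\tau)$ and $\ell=-c+\sigma$ on $\overline\Delta(w_0,e^{-j})$. The set $O=\{w\in\Delta(w_0,\tau):h_j(z,w)<\ell(w)\}$ is relatively compact in $\Delta(w_0,\tau)$. By Lemma \ref{l:h}(b) it contains $\overline\Delta(w_0,e^{-j})$ once $j$ is large, independently of $(z,w_0)$. The comparison principle gives
$$\int_Odd^ch_j(z,\cdot)\ge\int_Odd^c\ell=2\pi\sigma/j.$$
Since $g_j\ge\sigma$ on $O$, (a) holds with $b=2\pi\sigma^{2m+7}$.

If $z\notin N$, the compact set $\{w:\omega(z,w)\ge a\}$ is polar. So it has zero length and misses arbitrarily small circles about $w_0$. On such a circle $h_j(z,\cdot)>-a$ for large $j$, by Lemma \ref{l:h}(a). Thus (b) follows from (a).
\end{proof}

These two lemmas already bound the size of the fibers.

\begin{corollary}\label{c:fin}
For quasi-every $z$ the sets $\{w:(z,w)\in H_c\}$, $c>0$, are finite.
\end{corollary}
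\begin{proof}
Fix $0<c\le1$, and take $a=c/2$ and $\eta\equiv1$. The set of $z\notin N$ over which $H_c$ has infinitely many points is a Borel set. On it $F_j\to\infty$ by Lemma \ref{l:mass}(b). By Lemma \ref{l:en} and Fatou's lemma, it has measure zero for every $(dd^c\phi)^m$, $\phi\in\mathcal U$. Hence it is pluripolar. Now let $c=1/k$, $k=1,2,\dots$.
\end{proof}

Next we construct two test functions for Lemma \ref{l:bal}. The first detects the presence of a point in a fiber, and the second detects the presence of two points. Assume that $\supp\eta$ has diameter less than $1$. Fix a smooth convex non-decreasing function $\chi$ on $\RR$ with $\chi=0$ on $(-\infty,-1]$, $\chi(-1/2)>0$ and $\chi(0)=1$. For $0<\eps<1$ put
$$\lambda(w_1,w_2)=\chi\Bigl(\frac{\log|w_1-w_2|}{\log(1/\eps)}\Bigr).$$
This is a smooth plurisubharmonic function. It vanishes for $|w_1-w_2|\le\eps$, it is at least $\chi(-1/2)$ for $|w_1-w_2|\ge\sqrt\eps$, and it is at most $1$ on $(\supp\eta)^2$. Define
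$$\Psi_j=\frac{F_j}{1+F_j},\qquad\Psi_{j,\eps}(z)=\frac1{(1+F_j(z))^2}\iint\lambda^2\,d\mu_{j,z}(w_1)\,d\mu_{j,z}(w_2).$$
Both functions are of class $C^2$ and take values in $[0,1]$.

\begin{lemma}\label{l:test}
The seminorms $\|\Psi_j\|$ and $\|\Psi_{j,\eps}\|$ are bounded independently of $j$ and $\eps$.
\end{lemma}
\begin{proof}
Let $s$ be a function and $\alpha$ a $(1,0)$-form, both continuous with compact support. The $(1,0)$-form $\gamma=\pi_*(s\alpha\wedge\Theta)$ satisfies
\begin{equation}\label{e:cs}
i\gamma\wedge\bar\gamma\le\pi_*(|s|^2\Theta)\;\pi_*(i\alpha\wedge\bar\alpha\wedge\Theta).
\end{equation}
To see this, restrict to a complex line in the base with coordinate $\zeta$. Then apply the Cauchy--Schwarz inequality for the semipositive form $(\alpha,\beta)\mapsto\pi_*(i\alpha\wedge\bar\beta\wedge\Theta)$ with $\beta=\bar s\,d\zeta$.

Since $\Theta$ is closed, $\partial F=2\pi_*(\kappa\,\partial\kappa\wedge\Theta)$. So \eqref{e:cs} gives $[F]\le4FE$. Hence $[\Psi_j]\le4E$, and $\|\Psi_j\|\le C$ by Lemma \ref{l:en}.

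For $\tilde\kappa=\kappa/\sqrt{1+F}$ we have $\pi_*(\tilde\kappa^2\Theta)\le1$ and
$$\pi_*([\tilde\kappa]\wedge\Theta)\le\frac{2E}{1+F}+\frac{F\,[F]}{2(1+F)^3}\le4E.$$
On $B\times\CC^2$, with the projection $\pi'(z,w_1,w_2)=z$, put
$$\rho=\tilde\kappa(z,w_1)\tilde\kappa(z,w_2),\qquad\Theta'=\Theta(z,w_1)\wedge\Theta(z,w_2).$$
The form $\Theta'$ is closed and positive, and $\Psi_{j,\eps}=\pi'_*(\lambda^2\rho^2\Theta')$. By Fubini's theorem,
\begin{equation}\label{e:rho}
\pi'_*([\rho]\wedge\Theta')\le4\,\pi_*(\tilde\kappa^2\Theta)\,\pi_*([\tilde\kappa]\wedge\Theta)\le16E.
\end{equation}
Inequality \eqref{e:cs} holds equally for $\pi'$ and $\Theta'$. As $\Psi_{j,\eps}\le1$, it gives
\begin{equation}\label{e:psi}
[\Psi_{j,\eps}]\le4\pi'_*([\lambda\rho]\wedge\Theta')\le8\pi'_*\bigl((\lambda^2[\rho]+\rho^2[\lambda])\wedge\Theta'\bigr).
\end{equation}

Let $T\in\mathcal T$, which we may again take smooth, and let $R=\Theta'\wedge T$. Then
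$$0\le\int\rho^2\lambda\,dd^c\lambda\wedge R=-\int\rho^2[\lambda]\wedge R-2\int\rho\lambda\,d\rho\wedge d^c\lambda\wedge R.$$
By the Cauchy--Schwarz inequality, $\int\rho^2[\lambda]\wedge R\le4\int\lambda^2[\rho]\wedge R$. Together with \eqref{e:rho} and \eqref{e:psi} this yields
$$\int[\Psi_{j,\eps}]\wedge T\le40\int[\rho]\wedge R\le640\int E\wedge T\le C.\qedhere$$
\end{proof}

We can now describe the level sets $H_c$.

\begin{theorem}\label{t:loc}
Suppose that $K$ satisfies \eqref{e:cap}, and let $c>0$. Then quasi-every point of $\CC^m$ has an $\cF$-open neighborhood $W$ such that $H_c\cap\pi^{-1}(W)$ is covered by the graphs of finitely many $\cF$-holomorphic functions on $W$. These functions are continuous on $W$ in the Euclidean topology.
\end{theorem}
\begin{proof}
We may assume that $c\le1$, and we need only consider points of $B$. Let $\Delta_1\subset\dots\subset\Delta_4$ be concentric closed disks with radii $r,2r,3r,4r$, where $r<1/8$. Put
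$$Z_s(z)=\{w\in\Delta_s:\ \omega(z,w)\ge c/s\},\qquad s=1,\dots,4.$$
These sets increase with $s$. Define
\begin{gather*}
X=\{z\in B\setminus N:\ Z_1(z)\ne\emptyset,\ \#Z_4(z)=1\},\\
Y'=\{z\in B:Z_2(z)=\emptyset\},\qquad Y''=\{z\in B:\#Z_3(z)\ge2\}.
\end{gather*}
The set $X$ is Borel, $Y'$ is open, and $Y''$ is an $F_\sigma$ set.

By the {\it cutoff of order} $s\in\{1,2,3\}$ we mean $\kappa_j$ formed with a number $a\in(c/(s+1),c/s)$ and a function $\eta$ that equals $1$ near $\Delta_s$ and is supported in $\Delta_{s+1}$. For this cutoff, Lemma \ref{l:mass} applies to the points of $Z_s(z)$, with $c/s$ in place of $c$. By Lemma \ref{l:h}(a),
\begin{equation}\label{e:supp}
\text{if }x_j\in\supp\kappa_j\text{ and }(z,w)\text{ is a cluster point of }\{x_j\},\text{ then }w\in Z_{s+1}(z).
\end{equation}

{\it Step 1: $X$ meets the $\cF$-closure of $Y'$ in a pluripolar set.} Suppose not, and take $\nu$ and $\nu_k$ from Lemma \ref{l:bal}. We use the cutoff of order $1$. At each point of $X$ we have $F_j\ge b$ for large $j$, by Lemma \ref{l:mass}(b). So
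$$\liminf_j\int\Psi_j\,d\nu\ge\frac b{1+b}\,\nu(B)>0.$$
At each point of $Y'$ we have $F_j=0$ for large $j$, by \eqref{e:supp}. So $\int\Psi_j\,d\nu_k\to0$ for every fixed $k$. For large $k$ this contradicts \eqref{e:bal} and Lemma \ref{l:test}.

{\it Step 2: $X$ meets the $\cF$-closure of $Y''$ in a pluripolar set.} Suppose not, and again take $\nu$ and $\nu_k$ from Lemma \ref{l:bal}. Now we use the cutoff of order $3$. If $z\in X$, then by \eqref{e:supp} the supports of $\mu_{j,z}$ shrink to a point. So for every $\eps$ we have $\Psi_{j,\eps}(z)=0$ for large $j$, and
\begin{equation}\label{e:zero}
\lim_j\int\Psi_{j,\eps}\,d\nu=0.
\end{equation}

Put $\beta=\nu(B)/4$ and fix $k$ so large that $\nu_k(B)>3\beta$. The measure $\nu_k$ is carried by $Y''\setminus N$. So we can choose $\eps$ such that the set of $z\notin N$ for which $Z_3(z)$ has diameter greater than $\sqrt\eps$ has $\nu_k$-measure greater than $3\beta$. For each such $z$, Lemma \ref{l:mass}(b), applied at two points of $Z_3(z)$, shows that for large $j$
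$$(1+F_j(z))^2\,\Psi_{j,\eps}(z)\ge b^2\chi(-1/2)^2.$$
Hence, for large $j$, this inequality holds on a set of $\nu_k$-measure greater than $2\beta$. By Lemma \ref{l:en}, $\nu_k\{F_j>C/\beta\}\le\beta$. Therefore
$$\liminf_j\int\Psi_{j,\eps}\,d\nu_k\ge\beta\,b^2\chi(-1/2)^2(1+C/\beta)^{-2}.$$
The right side does not depend on $k$ or $\eps$. For large $k$ this contradicts \eqref{e:zero}, \eqref{e:bal} and Lemma \ref{l:test}.

{\it Step 3: holomorphy.} By Steps 1 and 2, quasi-every point of $X$ has an $\cF$-open neighborhood $W\subset B$ that misses $Y'\cup Y''$. For $z\in W$ the sets $Z_2(z)$ and $Z_3(z)$ consist of the same single point $f(z)$. The graph of $f$ is relatively closed in $W\times\Delta_3$, so $f$ is continuous on $W$. We claim that $f$ is $\cF$-holomorphic. By Lemma \ref{l:hol}, it suffices to construct approximations $f_j$ on an arbitrary compact set $W_0\subset W$.

We use the cutoff of order $2$. Take $\tau$ as in Lemma \ref{l:mass}(a), so small that $\eta=1$ within distance $\tau$ of $\Delta_2$. On the compact set $\{(z,w):z\in W_0,\ |w-f(z)|=\tau\}$ we have $\omega<c/3<a$. By Lemma \ref{l:h}(a), $h_j>-a$ on this set for large $j$. Then Lemma \ref{l:mass}(a) gives $F_j\ge b$ on $W_0$. So the barycenter of $\mu_{j,z}$,
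$$f_j=\pi_*(w\kappa_j^2\Theta_j)/F_j,$$
is a $C^1$ function near $W_0$.

By \eqref{e:supp} and the continuity of $f$, there are $\delta_j\to0$ such that $|w-f(z)|\le\delta_j$ on $\supp\kappa_j\cap\pi^{-1}(W_0)$. Thus $|f_j-f|\le\delta_j$ on $W_0$. Since $w$ is holomorphic and $\Theta_j$ is closed,
$$\dbar f_j=\frac2{F_j}\,\pi_*\bigl((w-f_j(z))\,\kappa_j\,\dbar\kappa_j\wedge\Theta_j\bigr).$$
Let $\gamma_j$ be the complex conjugate of this form. By \eqref{e:cs}, $i\gamma_j\wedge\bar\gamma_j\le C\delta_j^2E_j$ on $W_0$. We apply Lemma \ref{l:en} with $T$ a constant multiple of $(dd^c|z|^2)^{m-1}$ and get $\int_{W_0}|\dbar f_j|^2\le C\delta_j^2\to0$. This proves the claim.

{\it Step 4.} Carry out Steps 1--3 for all systems of disks with rational center and rational $r$. Let $z_0$ lie outside $N$, outside the exceptional set of Corollary \ref{c:fin}, and outside the countably many exceptional sets of Steps 1 and 2. The fiber of $H_{c/4}$ over $z_0$ is finite. So each point $w_0$ of the fiber of $H_c$ is an interior point of $\Delta_1$ for some rational system with $Z_4(z_0)=\{w_0\}$. For this system $z_0\in X$. By Step 3, over an $\cF$-neighborhood of $z_0$ the points of $H_c$ with $w\in\Delta_1$ lie on one graph of the required kind. Since $H_c$ is compact, these finitely many disks $\Delta_1$ contain the fibers of $H_c$ over all points near $z_0$.
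\end{proof}

\section{The hull of an analytic set}\label{S:hu}

To apply Theorem \ref{t:loc} we check \eqref{e:cap} for graphs.

\begin{lemma}\label{l:cap}
Let $f$ be a holomorphic function near the polydisk $\{\max|z_i|\le3r\}$, and let $\Omega\subset\CC^{m+1}$ be a ball containing its graph over this polydisk. Then the graph $K$ of $f$ over $\{\max|z_i|\le r\}$ satisfies \eqref{e:cap} for all large $j$.
\end{lemma}
\begin{proof}
Use the coordinates $z$ and $w'=w-f(z)$. For some $\delta>0$, the domain $\Omega$ contains the polydisk $\Omega'=\{|z_i|<3r,\ |w'|<\delta\}$. For large $j$, the set $K_j$ lies in the polydisk $Q_j=\{|z_i|\le2r,\ |w'|\le Ce^{-j}\}$. Hence
$$\capa(K_j,\Omega)\le\capa(Q_j,\Omega')=\frac{(2\pi)^{m+1}}{(\log\frac32)^m\,(j+\log(\delta/C))}.\qedhere$$
\end{proof}

We return to the setting of Section \ref{S:pe} and prove the main theorem.

\begin{theorem}\label{t:main}
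Let $D\subset\CC^n$ be a pseudoconvex domain, and let $A$ be an irreducible analytic set of dimension $m$, $0<m<n$, in an open subset of $D$. Suppose that $\pi:\CC^n\to\CC^m$ has rank $m$ at some regular point of $A$. Then there are countably many sheets $\Sigma_i$ linked to $\Sigma_0$ and a pluripolar set $P\subset\CC^m$ such that
$$\bigcup_i\Sigma_i\ \subset\ \widehat A\ \subset\ A^*_D\ \subset\ \bigcup_i\Sigma_i\ \cup\ \pi^{-1}(P).$$
\end{theorem}
\begin{proof}
By Proposition \ref{p:easy} only the last inclusion needs proof. Let $K\subset\Sigma_0$ be the graph over a small closed polydisk. A function in $\psh(D)$ that is $-\infty$ on $K$ is $-\infty$ on $A$, so $A^*_D=K^*_D$. By \eqref{e:LP} it suffices to fix a hyperconvex domain $\Omega$ with $K\subset\Omega\Subset D$ and to prove the inclusion for the set $\{\omega>0\}$, where $\omega=\omega(\cdot,K,\Omega)$.

First we cover this set by sheets. For $l=1,\dots,n-m$ let $p_l(z,w)=(z,w_l)$, and let $\Omega_l\subset\CC^{m+1}$ be a large ball containing $p_l(\Omega)$. Composing plurisubharmonic functions with $p_l$, we see that
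$$\omega(x)\le\omega(p_l(x),p_l(K),\Omega_l).$$
By Lemma \ref{l:cap}, Theorem \ref{t:loc} applies to each $p_l(K)$. We combine the functions that it gives for the different $l$ in all possible ways. It follows that, for each $c>0$, quasi-every point of $\CC^m$ has an $\cF$-open neighborhood $W$ over which $H_c$ is covered by the graphs of finitely many continuous $\cF$-holomorphic maps $f:W\to\CC^{n-m}$.

For each $c=1/k$ we select, by the quasi-Lindel\"of property, countably many of these sets $W$ that cover $\CC^m$ up to a pluripolar set. For each selected $W$ and each of its maps $f$, we split the $\cF$-open set $\{z\in W:(z,f(z))\in D\}$ into its $\cF$-components $V$. The graphs of the maps $f$ over the sets $V$, together with $\Sigma_0$, form a countable family $\mathcal S$ of sheets.

Call a sheet in $\mathcal S$ {\it good} if it is linked to $\Sigma_0$, and {\it bad} otherwise. By Proposition \ref{p:easy}, a good sheet meets a bad one over a pluripolar set. Let $P_0$ be the union of these countably many pluripolar sets and of the sets left uncovered by the $W$'s for $c=1/k$, $k=1,2,\dots$. Every point of $\{\omega>0\}\setminus\pi^{-1}(P_0)$ lies on a good sheet or on a bad sheet, but not on both. We call the point good or bad accordingly.

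Take balls $B'\Subset B$ with $\pi(\overline\Omega)\subset B'$. Let $u$ be the function given by Lemma \ref{l:qo} for $P_0$ and for all the selected sets $W$ and $V$. We claim that for $c=1/k$ and $M>0$ the good points and the bad points of the compact set
$$L=\{x\in H_c:\ u(\pi(x))\ge-M\}$$
form two disjoint compact sets.

Indeed, $L$ misses $\pi^{-1}(P_0)$. Suppose that $x_i\to x$ in $L$. The point $\pi(x)$ lies in one of the sets $W$ selected for $c$. By the choice of $u$, so does $\pi(x_i)$ for large $i$. After passing to a subsequence, the $x_i$ lie on the graph of one of the maps $f$ belonging to $W$. By continuity $x$ lies on this graph too. As $x\in D$, the point $\pi(x)$ belongs to one of the components $V$ associated with $f$, and again $\pi(x_i)\in V$ for large $i$. Thus $x$ and these $x_i$ lie on the same sheet, and the claim follows.

It remains to show that $u(\pi(x_0))=-\infty$ at every bad point $x_0$. Then the part of $\{\omega>0\}$ not covered by good sheets lies over the pluripolar set $\{u=-\infty\}$.

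Suppose that $u(\pi(x_0))>-\infty$, and let $\gamma=\omega(x_0)>0$. Choose $\eps>0$ such that $\eps|x|^2\le\gamma/4$ on $\Omega$ and $\eps u(\pi(x_0))\ge-\gamma/4$. The function
$$\Phi=\omega+\eps\,u\circ\pi+\eps|x|^2$$
is upper semicontinuous on $\Omega$, and $\Phi(x_0)\ge3\gamma/4$. Wherever $\Phi\ge3\gamma/4$ we have $\omega\ge\gamma/2$ and $\eps\,u\circ\pi\ge-1$. So $\{\Phi\ge3\gamma/4\}\subset L$ if $c=1/k\le\gamma/2$ and $M=1/\eps$.

Let $q$ be a point where $\Phi$ attains its maximum over the bad points of $L$. Every $x\in\Omega$ with $\Phi(x)>\Phi(q)$ is a good point of $L$, and such points do not accumulate at $q$. Hence $\Phi$ has a local maximum at $q$. But $q\notin K$, because $K$ lies on the good sheet $\Sigma_0$. This contradicts Lemma \ref{l:max}.
\end{proof}

In particular, $\pi(A^*_D)$ is the union of the $\cF$-domain $\pi(\widehat A)$ and a pluripolar set. Also, if every sheet adjacent to a graph $\Gamma$ of a holomorphic function on a domain in $\CC^m$ is contained in $\Gamma$, then $\Gamma$ coincides with its hull outside a pluripolar set of fibers. The next corollary is the Poincar\'e--Volterra theorem for pluripolar hulls.

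\begin{corollary}\label{c:pv}
Let $D$ and $A$ be as in Theorem \ref{t:main}, and let $p:D\to\CC^m$ be a holomorphic map whose restriction to $A$ has rank $m$ at some regular point. Then $A^*_D\cap p^{-1}(z)$ is at most countable for quasi-every $z\in\CC^m$.
\end{corollary}
\begin{proof}
The embedding $\iota(x)=(p(x),x)$ of $D$ into $\CC^m\times D$ maps $A^*_D$ into the hull of $\iota(A)$. Apply Theorem \ref{t:main} to $\iota(A)$.
\end{proof}

Exceptional fibers do occur. The hull of a piece of the graph of $z_1/z_2$ contains the whole line over the origin.

Like analytic continuation, passage to the hull is reversible between sets of the same dimension.

\begin{corollary}\label{c:sym}
Let $A$ and $A'$ be irreducible analytic sets of the same dimension $m$, $0<m<n$, in open subsets of a pseudoconvex domain $D\subset\CC^n$. If $A'\subset A^*_D$, then $A\subset(A')^*_D$, and the two hulls coincide.
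\end{corollary}
\begin{proof}
Choose linear coordinates in which $A$ and $A'$ contain graphs $\Sigma_0$ and $\Sigma_0'$ over polydisks in $\CC^m$. By Theorem \ref{t:main}, $\Sigma_0'$ meets one of the sheets $\Sigma_i$ over a non-pluripolar set. By Proposition \ref{p:easy} it is adjacent to this sheet. Hence $\Sigma_0$ is linked to $\Sigma_0'$, and $\Sigma_0\subset(A')^*_D$. Since $A$ is irreducible, $A\subset(A')^*_D$.
\end{proof}

\section{A holomorphic function on a ball whose hull has a part without fine analytic structure}\label{S:ex}

We finally show that the part of the hull over $P$ can be as complicated as the closed hull of any compact pluripolar set in $\CC^m$. We write $\Gamma_f(S)$ for the graph of $f$ over a set $S$. The construction uses rapidly convergent series, in the manner of \cite{LMP} and \cite[Section 3]{PW}.

\begin{theorem}\label{t:ex}
Let $B\subset\CC^m$ be a ball, and let $K\subset B$ be a compact pluripolar set whose hull $E=K^*_{\CC^m}$ is closed. There is a continuous function $f$ on $\overline B\cup E$, holomorphic on $B$, such that
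$$\Gamma_f(B\cup E)\subset\bigl(\Gamma_f(B)\bigr)^*_{\CC^{m+1}}\subset\Gamma_f(\overline B\cup E).$$
\end{theorem}
\begin{proof}
Put $X=\overline B\cup E$ and $X_R=\overline B\cup\{z\in E:|z|\le R\}$. Let $z_0\notin X$. There is a real affine function $\ell$ with $\ell\le0$ on $\overline B$ and $\ell(z_0)>0$. There is also $u\in\psh(\CC^m)$ with $u|_E=-\infty$ and $u(z_0)>-\infty$. For small $\eps$, the value of $\ell+\eps u$ at $z_0$ exceeds its maximum on $X_R$. Since plurisubharmonic and polynomial hulls in $\CC^m$ coincide, there is a polynomial $Q$ with $|Q|<1$ on $X_R$ and $|Q(z_0)|>1$.

For each $R=1,2,\dots$, finitely many of the sets $\{|Q|>1\}$ obtained in this way cover the compact set $\{|z|\le R,\ \dist(z,X)\ge1/R\}$. We list these polynomials in one sequence $Q_1,Q_2,\dots$. Then $|Q_k|<1$ on $X_{R_k}$, where $R_k\to\infty$, and for each $z\notin X$ we have $|Q_k(z)|>1$ for infinitely many $k$.

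Let $p_0=0$, $d_0=1$ and $p_k=p_{k-1}+Q_k^{N_k}$. Here $N_k$ and then $d_k\ge d_{k-1}$ are chosen so large that
$$|Q_k^{N_k}|\le2^{-k}e^{-kd_{k-1}}\ \text{ on }X_{R_k},\qquad1+|p_k(z)|\le(2+|z|)^{d_k}\ \text{ on }\CC^m.$$
The $p_k$ converge to a function $f$ uniformly on compact subsets of $X$, and they diverge at every point outside $X$. On $B$ we have $|f-p_k|\le e^{-kd_k}$.

The functions $v_k=d_k^{-1}\log|w-p_k(z)|$ are locally uniformly bounded above on $\CC^{m+1}$, and $v_k\le-k$ on $\Gamma_f(B)$. If $(z_0,w_0)\notin\Gamma_f(X)$, then $p_k(z_0)$ does not tend to $w_0$. So there are indices $k_i\ge2^i$ for which $v_{k_i}(z_0,w_0)$ is bounded below. The plurisubharmonic function $\sum2^{-i}v_{k_i}$ is then finite at $(z_0,w_0)$ and equals $-\infty$ on $\Gamma_f(B)$. This proves the second inclusion.

For the first inclusion, suppose that $\psi\in\psh(\CC^{m+1})$ equals $-\infty$ on $\Gamma_f(B)$ and is finite at $(z_0,f(z_0))$ for some $z_0\in E$. By \eqref{e:LP} there is a ball $\Omega\supset K$ for which $\omega=\omega(\cdot,K,\Omega)$ has a value $\gamma=\omega(z_0)>0$. Moreover, $\omega=0$ outside $E$. Let $\psi_s$ be continuous plurisubharmonic functions decreasing to $\psi$. After subtracting a constant we may assume that $\psi_1<0$ on $\Gamma_f(E\cap\overline\Omega)$.

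Choose $\eps>0$ with $\eps|z|^2\le\gamma/4$ on $\Omega$ and $\eps\psi(z_0,f(z_0))>-\gamma/4$. Taking first $s$ and then $k$ large, we arrange that the continuous plurisubharmonic function $\psi'(z)=\eps\psi_s(z,p_k(z))$ satisfies
$$\psi'<0\ \text{ on }E\cap\overline\Omega,\qquad\psi'<-2\ \text{ on }K,\qquad\psi'(z_0)>-\gamma/4.$$
Let $q$ be a point where $\Phi=\omega+\psi'+\eps|z|^2$ attains its maximum over $E\cap\overline\Omega$. Then $\Phi(q)\ge3\gamma/4$, so $q\notin K$ and $\omega(q)\ge\gamma/2$. As $\omega=0$ outside $E$ and $\psi'$ is continuous, $\Phi<\Phi(q)$ at the points near $q$ that are not in $E$. Thus $\Phi$ has a local maximum at $q\in\Omega\setminus K$, contrary to Lemma \ref{l:max}.
\end{proof}

Edlund and El Marzguioui \cite{EE} asked whether a finely holomorphic curve in the hull of a graph passes through each point of this hull. Their question concerns functions of one variable. Their own example, combined with Theorem \ref{t:ex}, shows that for several variables the answer is negative.

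\begin{corollary}
For every $m\ge2$ there is a holomorphic function $f$ on a ball $B\subset\CC^m$ such that the part of $(\Gamma_f(B))^*_{\CC^{m+1}}$ outside $\overline B\times\CC$ is non-empty and contains no non-constant finely holomorphic curve.
\end{corollary}
\begin{proof}
In \cite[Section 3]{EE} a closed complete pluripolar set $X\subset\CC^2$ is constructed with the following properties. It projects onto the first coordinate axis. It contains no non-constant finely holomorphic curve. The set $X_0=X\cap\{|z_1|\le1\}$ is compact, and $(X_0)^*_{\CC^2}=X$.

Apply Theorem \ref{t:ex} to $K=X_0\times\{0\}\subset\CC^m$ and to a ball $B$ containing $K$. Then $E=X\times\{0\}$, and the part of the hull outside $\overline B\times\CC$ is the non-empty set $\Gamma_f(E\setminus\overline B)$. A finely holomorphic curve in this set projects to such a curve in $X$, and so it is constant.
\end{proof}

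\begin{thebibliography}{MW2}

\bibitem[BT1]{BT1} E. Bedford and B. A. Taylor, {\it A new capacity for plurisubharmonic functions}, Acta Math. {\bf 149} (1982), 1--40.

\bibitem[BT2]{BT2} E. Bedford and B. A. Taylor, {\it Fine topology, \v Silov boundary, and $(dd^c)^n$}, J. Funct. Anal. {\bf 72} (1987), 225--251.

\bibitem[B]{B} Z. B\l ocki, {\it Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. {\bf 41} (1993), 151--157.

\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, {\it Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. {\bf 59} (2006), 754--768.

\bibitem[EEW]{EEW} A. Edigarian, S. El Marzguioui and J. Wiegerinck, {\it The image of a finely holomorphic map is pluripolar}, arXiv:math/0701136.

\bibitem[EW1]{EW1} A. Edigarian and J. Wiegerinck, {\it Graphs that are not complete pluripolar}, Proc. Amer. Math. Soc. {\bf 131} (2003), 2459--2465.

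\bibitem[EW2]{EW2} A. Edigarian and J. Wiegerinck, {\it Determination of the pluripolar hull of graphs of certain holomorphic functions}, Ann. Inst. Fourier {\bf 54} (2004), 2085--2104.

\bibitem[EE]{EE} T. Edlund and S. El Marzguioui, {\it Pluripolar hulls and fine analytic structure}, arXiv:0709.2102.

\bibitem[EJ]{EJ} T. Edlund and B. J\"oricke, {\it The pluripolar hull of a graph and fine analytic continuation}, Ark. Mat. {\bf 44} (2006), 39--60; arXiv:math/0405025.

\bibitem[EFW]{EFW} M. El Kadiri, B. Fuglede and J. Wiegerinck, {\it Plurisubharmonic and holomorphic functions relative to the plurifine topology}, arXiv:1011.4472.

\bibitem[MW1]{MW1} S. El Marzguioui and J. Wiegerinck, {\it The pluri-fine topology is locally connected}, Potential Anal. {\bf 25} (2006), 283--288.

\bibitem[MW2]{MW2} S. El Marzguioui and J. Wiegerinck, {\it Continuity properties of finely plurisubharmonic functions and pluripolarity}, arXiv:0906.2081.

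\bibitem[F]{F} B. Fuglede, {\it Sur les fonctions finement holomorphes}, Ann. Inst. Fourier {\bf 31} (1981), no. 4, 57--88.

\bibitem[K]{K} M. Klimek, {\it Pluripotential Theory}, Clarendon Press, Oxford, 1991.

\bibitem[LMP]{LMP} N. Levenberg, G. Martin and E. A. Poletsky, {\it Analytic disks and pluripolar sets}, Indiana Univ. Math. J. {\bf 41} (1992), 515--532.

\bibitem[LP]{LP} N. Levenberg and E. A. Poletsky, {\it Pluripolar hulls}, Michigan Math. J. {\bf 46} (1999), 151--162.

\bibitem[PW]{PW} E. Poletsky and J. Wiegerinck, {\it Graphs with multiple sheeted pluripolar hulls}, arXiv:math/0503325.

\bibitem[V]{V} G. Vigny, {\it Dirichlet-like space and capacity in complex analysis in several variables}, arXiv:0705.3164.

\bibitem[W1]{W1} J. Wiegerinck, {\it Plurifine potential theory}, arXiv:1207.0620.

\bibitem[W2]{W2} J. Wiegerinck, {\it Pluripolar hulls and fine holomorphy}, arXiv:2207.08172.

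\bibitem[Z]{Z} W. Zwonek, {\it A note on pluripolar hulls of graphs of Blaschke products}, Potential Anal. {\bf 22} (2005), 195--206.

\end{thebibliography}
\end{document}
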